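\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\bG}{\overline G}
\newcommand{\oG}{G^{\circ}}
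\newcommand{\sm}{\mathsf m}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\bf The density of states determines the local statistics\\ of mean-field random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric and complex Hermitian $N\times N$ random matrices with an arbitrary expectation and with independent or linearly correlated mean-field entries. Their density of states is given by the Dyson equation. The classification of its singularities by Ajanki, Erd\H os and Kr\"uger, and the edge and cusp universality theorems built on it, assume that the solution of this equation is bounded. We remove that assumption. At every energy where the predicted eigenvalue spacing is $o(N^{-1/2})$, the local eigenvalue statistics depend only on the symmetry type and on the shape of the density of states at the scale of the spacing. This condition is optimal. We also find all possible shapes. Unless the density is flat, its rescaled Stieltjes transform is the inverse of a meromorphic function of at most cubic growth, with real poles and positive integer residues. The Airy and Pearcey processes correspond to functions without poles. The entries need only $4+\eps$ moments.
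\end{abstract}

\noindent{\bf Keywords:} Dyson equation, Density of states, Wigner-type random matrix, Universality.\\
{\bf AMS Subject Classification:} 60B20, 15B52.

\section{Introduction}

Let $H=A+W$ be a self-adjoint $N\times N$ random matrix with expectation $A$, whose entries fluctuate on the scale $N^{-1/2}$. Its eigenvalue density is predicted by the \emph{Dyson equation}
\begin{equation}\label{MDE}
-M(z)^{-1}=z-A+\cS[M(z)],\qquad \cS[R]:=\E\,WRW,
\end{equation}
where $z$ lies in the upper half-plane $\Hh$ and $\Im M>0$. The \emph{density of states} $\varrho$ is the probability measure with Stieltjes transform $N^{-1}\Tr M$. For Wigner-type matrices, which have independent entries with variances $s_{ij}$ and $A=-\diag(a)$, equation \eqref{MDE} is the quadratic vector equation $-1/m_i=z+a_i+\sum_js_{ij}m_j$. In its broadest form, the Wigner--Dyson--Mehta conjecture says that the statistics of neighboring eigenvalues depend on $H$ only through its symmetry type and the local shape of $\varrho$.

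Ajanki, Erd\H os and Kr\"uger \cite{QVE} determined the possible shapes when $m$ is bounded. The density then vanishes only at square root edges and cubic root cusps, and two explicit shape functions describe the transition between these. The result was extended to \eqref{MDE} in \cite{AltEK}. Universality was subsequently proven in the bulk \cite{AEK2,AEK3,EKS1}, at the edges \cite{AEKS} and at the cusps \cite{EKS2,CEKS,EHR}.

Outside the bulk all of these theorems keep the hypothesis that $\norm M$ is bounded. This is a condition on the unknown of a nonlinear equation. The criteria for it in \cite[Chapter~6]{QVE} require that no row of $(a,S)$ be far from most other rows, and a few exceptional rows can destroy it \cite[Chapter~11]{QVE}. Nor is the hypothesis merely technical. Exactly solvable Gaussian models show that new statistics appear when it fails \cite{BBP,Pec,ADMV}. This leaves two questions: which shapes are possible in general, and does the shape still determine the statistics?

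We answer both, with no assumption on $A$ or on the size of $M$. Let $\eta_*$ be the eigenvalue spacing that $\varrho$ predicts at an energy $E$. For bounded $A$ and $E$ one always has $\eta_*=O(N^{-1/2})$, and on the scale $N^{-1/2}$ universality is known to fail \cite{CDF}. We prove that it holds whenever $\eta_*=o(N^{-1/2})$ (Theorem~\ref{thm:univ}). The possible shapes form an explicit infinite-dimensional family (Theorem~\ref{thm:shape}), which contains the flat shape of the bulk and the shapes of \cite{QVE}.

The results are stated in Section~\ref{sec:main}. Sections~\ref{sec:symbols} and \ref{sec:gauss} treat the shapes and an auxiliary Gaussian model. Section~\ref{sec:dyson} contains the stability analysis of \eqref{MDE} for unbounded solutions. The main theorems are proven in Section~\ref{sec:proofs}, and Section~\ref{sec:examples} gives examples.

\section{Set-up and main results}\label{sec:main}

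We write $\avg R=N^{-1}\Tr R$. The operator norm of a matrix is $\norm R$, its Schatten norms are $\norm R_p$, and $|R|_p$ is the $\ell^p$-norm of its entries. Norms of random variables are denoted by $\norm\cdot_{L^p}$. Convergence of holomorphic functions is always locally uniform.

Let $\beta=1$ in the real symmetric case and $\beta=2$ in the complex Hermitian case, and put $\kappa=2/\beta$. We consider
\begin{equation}\label{model}
H=A+W,\qquad W=\sum_\alpha\xi_\alpha B_\alpha,
\end{equation}
where the sum is finite and $A$, $B_\alpha$ are deterministic matrices of the given symmetry type. We assume the following, with positive constants $c,C$ and $\delta_0\le1$ independent of $N$.
\begin{itemize}
\item[\bf A1] \emph{Moments.} The $\xi_\alpha$ are real and independent, with $\E\xi_\alpha=0$, $\E\xi_\alpha^2=1$ and $\E|\xi_\alpha|^{4+\delta_0}\le C$.
\item[\bf A2] \emph{Summable dependence.} There are a symmetric $N\times N$ matrix $\Phi$ with non-negative entries and row sums at most $C$, and an at most $C$-to-one map $\alpha\mapsto(i,j)$, such that
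\[
|(B_\alpha)_{kl}|\le N^{-1/2}(\Phi_{ik}\Phi_{jl}+\Phi_{jk}\Phi_{il}).
\]
\item[\bf A3] \emph{Fullness.} $\E(\Tr WR)^2\ge cN^{-1}\Tr R^2$ for all $R$ of the given symmetry type.
\end{itemize}
Taking for $\Phi$ a multiple of the identity gives Wigner-type matrices with any variance profile $c/N\le s_{ij}\le C/N$. (For $\beta=2$ the real and imaginary parts of the off-diagonal entries are then independent, with comparable variances.) Taking $\Phi_{ik}=C(1+|i-k|)^{-s}$ with $s>1$ gives moving averages with slowly decaying correlations. The matrix $A$ is arbitrary.

\begin{convention}[Comparison relations]
We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. The same notation is used for positive definite matrices. The constants may depend on those in {\bf A1--3} and on fixed exponents and compact sets. They never depend on $N$, $A$ or $E$.
\end{convention}

\subsection{Shape of the density of states}

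For every positivity preserving $\cS$, equation \eqref{MDE} has a unique solution with $\Im M>0$. It is the Stieltjes transform of a positive semidefinite matrix-valued measure whose total mass is the identity \cite{HRS,AEK3}. We set $\rho(z)=\Im\avg{M(z)}$.

\begin{definition}[Local scale and profile]
Let $E=E_N\in\R$. The function $\eta\mapsto N\eta\rho(E+\ii\eta)$ increases from $0$ to $N$. The \emph{local scale} $\eta_*$ is the point where it equals $1$. With $M_*=M(E+\ii\eta_*)$ we define
\[
\rho_*:=\Im\avg{M_*}=\frac1{N\eta_*},\qquad \Lambda:=N\rho_*^2=\frac1{N\eta_*^2},\qquad
v_N(z):=\frac{\avg{M(E+\eta_*z)}-\Re\avg{M_*}}{\rho_*}.
\]
We call $v_N:\Hh\to\Hh$ the \emph{profile} of $\varrho$ at $E$.
\end{definition}

These quantities depend only on $N$, $\varrho$ and $E$. Since $v_N(\ii)=\ii$, every subsequence of $(v_N)$ has a convergent subsequence. Our only condition on the energy is
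\begin{equation}\label{cond}
\eta_*=o(N^{-1/2}),\qquad\text{that is,}\qquad\Lambda\to\infty .
\end{equation}

\begin{remark}[Meaning of the condition]
Let $I=[E-N^{-1/2},E+N^{-1/2}]$. For $\eta\le N^{-1/2}$ we have $N\eta\rho(E+\ii\eta)\ge\frac12N\eta^2\cdot N\varrho(I)$. Hence \eqref{cond} holds whenever $N\varrho(I)\to\infty$, however slowly. In words, it is enough that $\varrho$ predicts a diverging number of eigenvalues within distance $N^{-1/2}$ of $E$.
\end{remark}

\begin{definition}[Symbols]
A \emph{symbol} is a function
\begin{equation}\label{symbol}
\zeta(v)=q(v)-(1+v^2)\int_{\R\cup\{\infty\}}\frac{1+av}{a-v}\,\mu(\dd a),\qquad
\mu=b\,\delta_\infty+\sum_j\frac{\delta_{a_j}}{(1+a_j^2)^2},
\end{equation}
such that $\Im\zeta>0$ at some point of $\Hh$. Here $q$ is a real polynomial of degree at most two, $b\ge0$, and $(a_j)$ is a finite or infinite real sequence, with repetitions allowed, for which $\mu$ is finite. At $a=\infty$ the integrand equals $v$.
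\end{definition}

Each $a_j$ contributes a pole of residue one. We will see that for each $z\in\Hh$ the equation $\zeta(v)=z$ has exactly one solution $v_\zeta(z)\in\Hh$. We call $v_\zeta$ the profile of $\zeta$, and set
\[
\mathcal P:=\{v_\zeta:\ \zeta\text{ is a symbol with }\zeta(\ii)=\ii\}\cup\{v\equiv\ii\}.
\]

\begin{theorem}[Shapes]\label{thm:shape}
Assume {\bf A1--3} and \eqref{cond}. Then every limit point of $(v_N)$ belongs to $\mathcal P$. Every element of $\mathcal P$ is such a limit for a sequence of Wigner matrices with a diagonal expectation.
\end{theorem}

\subsection{Universality}

Let $\lambda_i$ be the eigenvalues of $H$, and let $\Xi_N=\sum_i\delta_{(\lambda_i-E)/\eta_*}$. Point configurations carry the vague topology. The following theorem is the main result of the paper.

\begin{theorem}[Universality]\label{thm:univ}
For $\beta\in\{1,2\}$ and $v\in\mathcal P$ there is a point process $\Pi_v^\beta$ with the following property. If $H$ satisfies {\bf A1--3}, the energies satisfy \eqref{cond}, and $v_N\to v$, then
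\[
\Xi_N\longrightarrow\Pi_v^\beta\qquad\text{in distribution.}
\]
For $v\equiv\ii$ the limit is the GOE or GUE sine process of intensity $1/\pi$.

Moreover, for all $\eps,K>0$, with probability tending to one, every normalized eigenvector $u$ with eigenvalue in $[E-K\eta_*,E+K\eta_*]$ satisfies $\max_i|u_i|^2\le\Lambda^{-1+\eps}$.
\end{theorem}

The process $\Pi_v^\beta$ is constructed in Proposition~\ref{prop:gauss} from a diagonal matrix plus a GOE or GUE matrix. Passing to subsequences gives a statement in which no limit is assumed.

\begin{corollary}[The density of states determines the statistics]
Let $(H,E)$ and $(\widetilde H,\widetilde E)$ have the same symmetry type and satisfy {\bf A1--3} and \eqref{cond}. If $v_N-\widetilde v_N\to0$, then $\E F(\Xi_N)-\E F(\widetilde\Xi_N)\to0$ for every bounded continuous $F$.
\end{corollary}

In \eqref{cond} one cannot replace $o(N^{-1/2})$ by $O(N^{-1/2})$; see Section~\ref{sec:optimal}.

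\subsection{Relationship with earlier results}

The edge and cusp theorems of \cite{AEKS,EKS2,CEKS,EHR} concern the symbols $v^2$ and $\alpha v-v^3$. They assume bounded $A$, bounded $M$ and finiteness of all moments. In return they give rates and convergence of correlation functions, and \cite{AEKS,EHR} allow correlations that are not of the linear form \eqref{model}. We obtain convergence in distribution without a rate. We do not use these theorems or the local laws behind them. The only universality result we use is that of Landon, Sosoe and Yau \cite{LSY}, which enters for $v\equiv\ii$.

For a deterministic matrix plus GUE, many local limits outside the bulk have been computed from the determinantal structure \cite{BH,TW,Pec,ADMV,CP,NV}. Related limits of infinite systems with $\beta=2$ are constructed in \cite{AL}. Critical finite rank perturbations for $\beta=1$ were treated in \cite{BV}. Non-universal behavior of deformed Wigner matrices on the scale $N^{-1/2}$ and above is described in \cite{CDF,LS}. A different route to the sine and Airy processes, through loop equations, was recently found in \cite{BoH}.

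\subsection{Outline of proofs}

{\scshape The large parameter.} All errors are measured in powers of $\Lambda$. Since $\Lambda$ may diverge arbitrarily slowly, no estimate may lose even a factor $\log N$.

\smallskip\noindent
{\scshape Stability without a uniform bound.} We replace $H$ by a matrix $H^t=H'+\sqrt{t/N}\,U$ with a GOE or GUE component, where $t$ is a small negative power of $\Lambda$. Removing this component makes the Dyson equation a strict contraction, whatever the size of $M$. This rests on the imaginary part of the equation, as does the structural $\mathrm L^2$-bound of \cite{QVE}. The resolvent of $H'$ is needed only at distance $t\rho_*$ from the real axis. By \eqref{cond} this is much larger than $N^{-1/2}$, so the Poincar\'e inequality and integration by parts suffice, as in \cite{PS}.

\smallskip\noindent
{\scshape The Gaussian model.} Given $H'$, the law of the spectrum of $H^t$ is encoded by a symbol with $N$ poles. We show that the local statistics depend continuously on the profile of this symbol. The reason is that distant poles act only through four power sums.

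\smallskip\noindent
{\scshape Comparison without a local law.} We return from $H^t$ to $H$ by moment matching \cite{TV,EYY}. Following an idea of \cite{TV}, we build a cutoff into the observable. Our cutoff is a weighted $\ell^p$-norm of the resolvent that controls its own derivatives. Thus no a priori information on the resolvent of $H$ is required.

\section{Symbols and profiles}\label{sec:symbols}

Let $\cN$ be the space of holomorphic functions $V$ on $\Hh$ with $\Im V\ge0$. They satisfy $|V'(z)|\le\Im V(z)/\Im z$. Therefore $|V(z)|\sim|V(\ii)|$ on compact sets, the sets $\{|V(\ii)|\le Q\}$ are compact in $\cN$, and
\begin{equation}\label{harnack}
\eta^{-1}|V(\ii)|\le|V(\ii\eta)|\le\eta|V(\ii)|,\qquad\eta\ge1 .
\end{equation}

Consider functions of the form
\begin{equation}\label{finite}
\zeta(v)=\gamma+Tv+\int\frac{\vartheta(\dd a)}{v-a},\qquad\gamma\in\R,\quad T>0,
\end{equation}
where $\vartheta$ is a finite positive measure of compact support. For each $z\in\Hh$ the equation $\zeta(v)=z$ has a unique solution $v_\zeta(z)\in\Hh$, and $v_\zeta$ is holomorphic \cite{Bia}. If $\vartheta=\sum_{j=1}^N\delta_{a_j}$, we call $\zeta$ a \emph{finite symbol}. The identity
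\[
\frac1{v-a}=-\frac{v+a}{1+a^2}-\frac{1+v^2}{(1+a^2)^2}\Big(\frac{1+av}{a-v}+a\Big)
\]
puts \eqref{finite} into the form \eqref{symbol}, with $\mu=(1+a^2)^{-2}\vartheta$. We also have
\begin{equation}\label{deriv}
\zeta'(v)-\frac{\Im\zeta(v)}{\Im v}=2\ii\Im v\int\frac{\bar v-a}{|v-a|^4}\,\vartheta(\dd a).
\end{equation}
The real part of the right side is $2(\Im v)^2\int|v-a|^{-4}\vartheta(\dd a)\ge0$. Hence $\Re v_\zeta'>0$, and $\Im v_\zeta(\ii\eta)$ increases with $\eta$. Finally, for $|\eps|\le1$ we put
\[
\varphi_\eps(v):=\frac1{v-1/\eps}+\eps+\eps^2v=-\frac{\eps^3v^2}{1-\eps v}.
\]

\begin{lemma}[Convergence of symbols]\label{lem:symbols}
Let $\zeta_k$ denote finite symbols.
\begin{itemize}
\item[(i)] Every symbol is a limit of finite symbols.
\item[(ii)] If $\zeta_k$ converges to a symbol $\zeta$, then $v_\zeta$ is well defined and $v_{\zeta_k}\to v_\zeta$.
\item[(iii)] If $v_{\zeta_k}$ converges to a non-constant function $v$, then $\zeta_k$ converges to a symbol $\zeta$ and $v=v_\zeta$. Moreover $q_k\to q$, and $\mu_k\to\mu$ weakly on the circle $\R\cup\{\infty\}$.
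\end{itemize}
\end{lemma}

\begin{proof}
(i) We approximate $\mu$ weakly by finite sums of atoms $(1+a^2)^{-2}\delta_a$. This leaves finitely many poles and a quadratic polynomial. The term $\pm sv^2$, $s>0$, is the limit of $\lfloor sr^3\rfloor\varphi_{\mp1/r}$ as $r\to\infty$. So $\zeta$ is a limit of functions $\gamma+Tv+\sum_j(v-a_j)^{-1}$ with real $T$. Eventually these have positive imaginary part somewhere in $\Hh$, which forces $T>0$.

(ii) If $w\in\Hh$ and $\zeta(w)\in\Hh$, then $v_{\zeta_k}(\zeta_k(w))=w$ for large $k$. Such a point $w$ exists, so the $v_{\zeta_k}$ are precompact among maps $\Hh\to\Hh$. Any limit $v$ satisfies $\zeta(v(z))=z$, and $v(\zeta(w))=w$ for all such $w$. This gives existence, uniqueness and convergence.

(iii) By Hurwitz's theorem $v$ is injective, and $\zeta_k\to v^{-1}$ on a small disc in $v(\Hh)$. The real part of \eqref{deriv} at the center of the disc bounds the masses of the $\mu_k$. The $q_k$ are then bounded too. A weak limit point of $\mu_k$ is again of the form in \eqref{symbol}. So every limit point of $\zeta_k$ is a symbol that equals $v^{-1}$ on the disc. This determines $\zeta$, and $\zeta$ determines $(q,\mu)$.
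\end{proof}

\begin{lemma}[Flat profiles]\label{lem:flat}
Let $\zeta_k$ be of the form \eqref{finite}, with profiles $v_k$. Suppose that $v_k(\ii)\to\ii$ and $n_k:=1/|v_k'(\ii)|\to\infty$. Then $|\zeta_k|\lesssim n_k$ on the disc $|v-\ii|<1/2$. If $\psi_k$ is holomorphic and uniformly $o(n_k)$ on this disc, then $\zeta_k+\psi_k$ has a zero at $\ii+o(1)$. In particular, $v_k(z_k)\to\ii$ whenever $z_k\in\Hh$ and $z_k=o(n_k)$.
\end{lemma}

\begin{proof}
After a real affine change of $v$ that tends to the identity, we have $\zeta_k(\ii)=\ii$. Then $q_k(v)-v$ is a real multiple of $1+v^2$. Thus $\zeta_k(v)=v-(1+v^2)h_k(v)$ with $h_k\in\cN$. Since $|h_k(\ii)|=|\zeta_k'(\ii)-1|/2$, we have $|h_k|\sim n_k$ on compact sets. Now apply Rouch\'e's theorem.
\end{proof}

\section{The Gaussian model}\label{sec:gauss}

Let $U$ be a GOE or GUE matrix with off-diagonal variance $1$ and diagonal variance $\kappa$. To a finite symbol $\zeta$ with $N$ poles we associate a random matrix and its \emph{field},
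\begin{equation}\label{gmodel}
X=\gamma+T\diag(a_j)+\sqrt T\,U,\qquad V(z)=\frac{z-\gamma}T+\Tr(X-z)^{-1}.
\end{equation}
The field is a random element of $\cN$. We denote its law by $\PP_\zeta$ and the expectation by $\E_\zeta$.

\begin{proposition}[Continuity in the profile]\label{prop:gauss}
Let $\zeta_k$ be finite symbols with $v_{\zeta_k}\to v$, where $v$ is non-constant or $v\equiv\ii$. Then the finite-dimensional distributions of $\Im V$ under $\PP_{\zeta_k}$ converge to a limit that depends only on $v$ and $\beta$. For $v\equiv\ii$ the limit is $\sum_j\Im(x_j-z)^{-1}$, where $(x_j)$ is the sine process of intensity $1/\pi$.
\end{proposition}

Such convergence implies that $V-\Re V(\ii)$ is tight and converges in distribution in $\cN$. The boundary measure $\pi^{-1}\Im V(x+\ii0)\dd x$ is a continuous function of $V$, and integer-valued measures form a closed set. So the spectrum of $X$ converges to a point process. This defines $\Pi_v^\beta$.

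\subsection{Concentration along characteristics}

The next lemma uses the method of characteristics of \cite{HL,SW}. For a resolvent $G$ we write $G_{xy}=\avg{x,Gy}$.

\begin{lemma}[Characteristics]\label{lem:char}
Let $\zeta$ be a finite symbol, $z\in\Hh$, $\eta=\Im z$, $v=v_\zeta(z)$ and $\ell=1+\log(T\Im v/\eta)$. Suppose that $C\ell\le K\le(\eta\Im v)^{1/2}$, with $C$ a large absolute constant. Then there is an event $\Omega$ with $\PP(\Omega^c)\le\mathrm e^{-cK^2/\ell}$ on which $|V(z)-v|\le K/\eta$. Moreover, $G=(X-z)^{-1}$ and $G_0=T^{-1}(\diag(a_j)-v)^{-1}$ satisfy
\[
\norm{\mathbf 1_\Omega(G-G_0)_{xy}}_{L^p}\le C_p\big(\Im(G_0)_{xx}\Im(G_0)_{yy}\big)^{1/2}
\]
for all deterministic vectors $x,y$. Finally, $\ell\le1+\log(1+N)$.
\end{lemma}

\begin{proof}
Let $m=\Tr G_0=v-(z-\gamma)/T$. Since $T\Im m\le N/\Im v$ and $\eta\Im v\ge1$, we get $T\Im v/\eta\le1+N$. This is the last claim.

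Let $X_s$, $0\le s\le T$, be the matrix Brownian motion from $\gamma+T\diag(a_j)$ to $X$. Put $z_s=z+(T-s)m$, $\eta_s=\Im z_s$ and $G_s=(X_s-z_s)^{-1}$. Then
\[
\dd G_s=(\Tr G_s-m)G_s^2\,\dd s+(\kappa-1)G_s^3\,\dd s-G_s\,\dd X_s\,G_s ,
\]
and
\[
\int_0^T\frac{\dd s}{\eta_s^2}=\frac1{\eta\Im v}\le K^{-2},\qquad\int_0^T\frac{\Im m}{\eta_s}\,\dd s=\ell-1 .
\]
Let $u_s=\eta_s(\Tr G_s-m)$, stopped when $|u_s|=K$, and let $\Omega$ be the event that it is not stopped. Before the stopping time, $b_s:=\Tr G_sG_s^*\le\Im m/\eta_s+K/\eta_s^2$. Hence $\int b_s\dd s\le\ell$.

The drift of $u_s$ is $u_s(\Tr G_s^2-\Im m/\eta_s)+O(b_s)$, and the real part of the bracket is at most $K/\eta_s^2$. The quadratic variation of $u_s$ grows at rate at most $2b_s$. By It\^o's formula, $(1+|u_s|^2)^{1/2}$ is at most $O(\ell)$ plus a martingale with quadratic variation at most $2\ell$. The exponential martingale inequality gives the bound on $\PP(\Omega^c)$.

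Let $I_x=\Im(G_s)_{xx}=\eta_s\norm{G_sx}^2$. Before the stopping time, the drift of $(G_s)_{xy}$ is at most $(K+1)\eta_s^{-2}(I_xI_y)^{1/2}$, and its quadratic variation grows at rate at most $2\eta_s^{-2}I_xI_y$. For $x=y$, It\^o's formula and Gronwall's inequality give $\E I_x^p\le C_pI_x(0)^p$ for the stopped process. The inequalities of Minkowski and Burkholder--Davis--Gundy then give the bound for all $x,y$.
\end{proof}

Suppose that $v_\zeta(\ii)$ stays in a compact subset of $\Hh$ and that $N\le r^C$. We apply the lemma with $K=(\log r)^2$ at $z=\ii C'K^2$. This is allowed because $\Im v_\zeta(\ii\eta)$ is increasing. Together with \eqref{harnack} it gives, for large $r$,
\begin{equation}\label{polylog}
\PP_\zeta\big(|V(\ii)|>C''(\log r)^8\big)\le1/r .
\end{equation}

\subsection{Exchange of distant poles}

We extend $V$ to the lower half-plane by reflection. A \emph{test function} is a smooth function $F$ of finitely many values $V^{(k)}(z)$, $z\notin\R$, that vanishes for $|V(\ii)|\ge Q$, for some $Q\ge1$. Test functions are bounded on $\cN$. Constants $C_F$ depend only on $F$.

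Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For
\begin{equation}\label{testQ}
F=\chi(|V(\ii)|/Q)\,f(V(z_1),\dots,V(z_k)),
\end{equation}
where $f$ is fixed and bounded with bounded derivatives, all constants $C_F$ below are $O(Q^{C_0})$ with an absolute constant $C_0$. Indeed, they arise from a bounded number of differentiations and multiplications by values of $V$.

Since $\Im V(\ii)\ge1/T$, we have $\E_\zeta F=0$ for $0<T\le1/Q$. In this subsection we allow every real $T$, and we set $\E_\zeta F=0$ for $T\le0$.

\begin{lemma}[One distant pole]\label{lem:onepole}
For every test function $F$ there are test functions $F_3$ and $F_4$ such that, for all $\zeta$ and $|\eps|\le1$,
\[
\big|\E_{\zeta+\varphi_\eps}F-\E_\zeta[F+\eps^3F_3+\eps^4F_4]\big|\le C_F|\eps|^5 .
\]
\end{lemma}

\begin{proof}
{\scshape Step 1 (Integration by parts).} A \emph{marked function} $\Psi(V,x)$ is a finite sum of products $F(V)r(x)$. Here $F$ is a test function, and $r$ is rational, has no real poles and vanishes at infinity. We write $\Res$ for the sum of the residues in $x$ off the real axis.

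Define the marked function $\partial F$ by the chain rule from $\partial V(z)=-(x-z)^{-2}$. Then $\partial F=O(x^{-2})$, and the gradient of $F$ with respect to $X$ is $\partial F(V,X)$. Let $[Vr]_-$ be the sum of the principal parts of $V(x)r(x)$ at the poles of $r$, and put
\[
\cD(Fr):=F\,[Vr]_-+(1-\kappa)Fr'-\kappa\,r\,\partial F,\qquad\nu_j(\Psi):=T\,\E\,\Psi(V,X)_{jj}.
\]
The last two terms of $\cD$ are $O(x^{-2})$, so $\Res\cD\Psi=\Res V\Psi$. We claim that
\begin{equation}\label{ibp}
a_j\nu_j(\Psi)=\E\Res\Psi+\nu_j(\cD\Psi),\qquad\sum_j\nu_j(\Psi)=\E\Res\big[(\gamma+T\cD-x)\Psi\big].
\end{equation}
It suffices to take $\Psi=F/(x-z)$ and then to differentiate in $z$. The second identity is the definition of $V$. For the first, let $G=(X-z)^{-1}$. Gaussian integration by parts gives
\[
\sqrt T\,\E[FUG]=-T\,\E\big[F(\Tr G)G+(\kappa-1)FG^2-\kappa\,G\,\partial F(V,X)\big].
\]
Insert $\sqrt T\,(UG)_{jj}=1+(z-\gamma-Ta_j)G_{jj}$ to obtain the first identity.

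\smallskip\noindent
{\scshape Step 2 (Derivatives in the parameters).} Put $L_kF=\Res\cD^k\partial F$. These are test functions, and $L_0F=0$. We claim that
\begin{equation}\label{params}
\begin{gathered}
\partial_\gamma\E F=\E L_1F,\qquad\partial_T\E F=\tfrac12\E L_2F,\\
\partial_{a_j}\E F=\nu_j(\partial F)=\sum_{k=1}^5a_j^{-k-1}\E L_kF+a_j^{-6}\nu_j(\cD^6\partial F).
\end{gathered}
\end{equation}
The first formula holds since $\partial_\gamma V=-V'$, and the third follows by iterating \eqref{ibp}. For the second, note that $(\gamma,T,a)\mapsto(s\gamma,s^2T,a/s)$ sends $V(z)$ to $V(z/s)/s$. Differentiating at $s=1$ gives
\[
\Big(\gamma\partial_\gamma+2T\partial_T-\sum_ja_j\partial_{a_j}\Big)\E F=\E\Res(xV\partial F).
\]
By \eqref{ibp},
\[
\sum_ja_j\partial_{a_j}\E F=\sum_j\nu_j(\cD\partial F)=\E\big[\gamma L_1F+TL_2F-\Res(x\cD\partial F)\big].
\]
Also $\Res(x\cD\partial F)=\Res(xV\partial F)$, because the other terms of $\cD\partial F$ are $O(x^{-3})$. The second formula follows.

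\smallskip\noindent
{\scshape Step 3 (The remainder).} Let $w_j=\nu_j((1+x^2)^{-1})=T\,\E\Im(X-\ii)^{-1}_{jj}\le T$. By the Schur complement formula, $(X-\ii)^{-1}_{jj}=(Ta_j-\omega)^{-1}$ with $\omega\in\Hh$ independent of $a_j$. Hence, with all other parameters fixed,
\begin{equation}\label{specavg}
\int_\R w_j\,\dd a_j=\pi .
\end{equation}
We have $\cD^6\partial F=L_6F/(x-\ii)+O((1+x^2)^{-1})$. For $|a_j|\ge Q+1$ we apply the first identity in \eqref{ibp} to $\Psi=L_6F/((a_j-V(\ii))(x-\ii))$. Since $(a_j-\cD)\Psi=L_6F/(x-\ii)+O((1+x^2)^{-1})$, this gives
\begin{equation}\label{rem}
|\nu_j(\cD^6\partial F)|\le C_F(1+w_j).
\end{equation}

\smallskip\noindent
{\scshape Step 4 (Conclusion).} We may assume $|\eps|\le1/(Q+1)$. Let $\zeta_s=\zeta+(v-1/s)^{-1}$. As $s\to0$, the field of $\zeta_s$ converges to that of the minor without the new row, which has law $\PP_\zeta$. We integrate the third formula of \eqref{params} over the position of the new pole. By \eqref{specavg} and \eqref{rem},
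\[
\E_{\zeta_\eps}F=\E_\zeta F-\sum_{k=1}^4\int_0^\eps s^{k-1}\E_{\zeta_s}L_kF\,\dd s+O(C_F|\eps|^5).
\]
We iterate this identity, and we expand in $\gamma$ and $T$ using \eqref{params}. It follows that $\E_{\zeta+\varphi_\eps}F$ is a polynomial of degree at most four in $\eps$, up to an error $O(C_F|\eps|^5)$ that is uniform in $\zeta$.

To identify the polynomial we may fix $\zeta$ and use the trivial bound on $w_j$. Then \eqref{params} gives
\[
\frac{\dd}{\dd\eps}\E_{\zeta+\varphi_\eps}F=-\E_{\zeta+\varphi_\eps}[\eps^2L_3F+\eps^3L_4F]+O_{\zeta,F}(\eps^4),
\]
because the terms with $L_1$ and $L_2$ cancel. The same formula, applied to $L_3F$ and $L_4F$, allows us to replace $\E_{\zeta+\varphi_\eps}$ by $\E_\zeta$ on the right. Thus the lemma holds with $F_3=-L_3F/3$ and $F_4=-L_4F/4$.
\end{proof}

\begin{lemma}[Exchange]\label{lem:exchange}
Let $(\eps_l)$ and $(\eps_l')$ be finite families in $[-1,1]$. Then
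\[
\big|\E_{\zeta+\sum\varphi_{\eps_l}}F-\E_{\zeta+\sum\varphi_{\eps'_l}}F\big|
\le C_F\Big(\sum_{k=3,4}\Big|\sum_l\eps_l^k-\sum_l(\eps'_l)^k\Big|+\sum_l|\eps_l|^5+\sum_l|\eps_l'|^5\Big).
\]
\end{lemma}

\begin{proof}
Add each $\varphi_{\eps_l}$ to $\zeta$ with probability $\theta$, and each $\varphi_{\eps'_l}$ with probability $1-\theta$, all independently. Let $\E^\theta$ be the resulting averaged expectation. Then $\partial_\theta\E^\theta F$ is a signed sum, over the members $\eps$ of both families, of the change caused by adding $\varphi_\eps$. By Lemma~\ref{lem:onepole} this change is the expectation of $\eps^3F_3+\eps^4F_4$ given that $\varphi_\eps$ is absent, up to $O(|\eps|^5)$. By the same lemma for $F_3$ and $F_4$, removing the conditioning costs $O(\eps^6)$. The coefficients $\E^\theta F_3$ and $\E^\theta F_4$ are now the same in all terms. Summing and integrating in $\theta$ proves the claim.
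\end{proof}

\begin{lemma}[Truncation]\label{lem:trunc}
Let $\zeta$ be a finite symbol with $1+|\zeta'(\ii)-\Im\zeta(\ii)|\le n$, and let $r\ge2$. There is a function $\zeta^{(r)}=\gamma+Tv+\sum_j(v-a_j)^{-1}$ with $O(nr^7)$ poles such that
\[
|\zeta(v)-\zeta^{(r)}(v)|\lesssim\frac nr(1+|v|)^4\quad\text{for }|v|\le\frac r2,\qquad|\E_\zeta F-\E_{\zeta^{(r)}}F|\le C_F\frac nr .
\]
\end{lemma}

\begin{proof}
Write $\zeta=\zeta^0+\sum_{|a_j|>r}\varphi_{1/a_j}$ and $p_k=\sum_{|a_j|>r}a_j^{-k}$. By \eqref{deriv} at $v=\ii$ we have $\mu(\R)+|\int a\,\mu(\dd a)|\le n$. Hence $\zeta^0$ has $O(nr^4)$ poles, and
\[
|p_3|\lesssim nr,\qquad p_4\lesssim n,\qquad\sum_{|a_j|>r}|a_j|^{-5}\lesssim n/r .
\]
Replace the numbers $1/a_j$, $|a_j|>r$, by $\lfloor p_4r^4/2\rfloor$ pairs $\pm1/r$ and by $\lfloor|p_3|r^6\rfloor$ copies of $r^{-2}\operatorname{sign}p_3$. The third and fourth power sums change by $O(n/r)$, and the new absolute fifth powers sum to $O(n/r)$. The first bound follows from the formula for $\varphi_\eps$, and the second from Lemma~\ref{lem:exchange}.
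\end{proof}

\subsection{Non-constant profiles}

\begin{proof}[Proof of Proposition~\ref{prop:gauss} for non-constant $v$]
By Lemma~\ref{lem:symbols}, $\zeta_k$ converges to a symbol $\zeta$. In particular Lemma~\ref{lem:trunc} applies with bounded $n$.

We first show that $\E_{\zeta_k}F$ converges for every test function $F$. Choose $r$ such that $\pm r$ are not poles of $\zeta$. Write $\zeta_k=\zeta_k^0+\psi_k$, where $\psi_k=\sum_{|a_j|>r}\varphi_{1/a_j}$. Since $(q_k,\mu_k)$ converges, the poles in $[-r,r]$ converge. So do the Taylor coefficients at $0$ of what remains of $\zeta_k$ after these poles are subtracted. Thus all parameters of $\zeta_k^0$ converge, and so do the power sums $p_3$ and $p_4$ of $\psi_k$. Lemma~\ref{lem:exchange} gives
\[
|\E_{\zeta_k}F-\E_{\zeta_k^0+\psi_m}F|\le C_F/r
\]
for all sufficiently large $k$ and $m$. For fixed $m$ the second expectation converges as $k\to\infty$, since it refers to a matrix of fixed size with convergent parameters. As $r$ is arbitrary, $\E_{\zeta_k}F$ converges.

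Next we prove tightness. For large $r$ and $k$, the function $\zeta_k^{(r)}$ is close to $\zeta$. It is therefore a finite symbol, and its profile is close to $v$ by Lemma~\ref{lem:symbols}(ii). So it satisfies \eqref{polylog}. Lemma~\ref{lem:trunc}, applied to \eqref{testQ} with $f=1$ and $Q\sim(\log r)^8$, gives
\[
\limsup_k\PP_{\zeta_k}\big(|V(\ii)|\ge Q\big)\lesssim Q^{C_0}/r .
\]
The right side tends to zero as $r\to\infty$. Hence $\PP_{\zeta_k}$ converges weakly. Interlacing two sequences shows that the limit depends only on $v$.
\end{proof}

\subsection{The constant profile}

We use the following case of \cite[Theorem~2.2]{LSY}, which is valid in both symmetry classes. Let $Y$ be a deterministic diagonal $N'\times N'$ matrix with $\norm Y\lesssim1$. Let $g\sim(N')^{-3/4}$, $s\sim(N')^{-1/2}$ and $\mathcal G=(N')^{-1/10}$. Suppose that $\Im\avg{(Y-z)^{-1}}\sim1$ for $|\Re z|\le\mathcal G$ and $g\le\Im z\le10$. Then the correlation functions of $Y+\sqrt{s/N'}\,U$ converge to those of the sine process, uniformly at energies in $[-\mathcal G/2,\mathcal G/2]$. The rescaling is by the density of the free convolution of the spectral measure of $Y$ with the semicircle law of variance $s$.

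Our matrix $X$ need not satisfy these hypotheses. We reduce to them by deleting distant poles.

\begin{proof}[Proof of Proposition~\ref{prop:gauss} for $v\equiv\ii$]
We drop the index $k$. Here $n=1/|v_\zeta'(\ii)|\to\infty$. Put $\tau=n^{1/10}$ and $L=\tau^2$. By Lemma~\ref{lem:flat}, we may apply Lemma~\ref{lem:trunc} with a constant multiple of $n$ and with $r=n^3$. Call the result $\hat\zeta$, and its parameters $\gamma,T,(a_j)$. By Lemma~\ref{lem:flat} again, $\hat\zeta$ and $\hat\zeta+\tau v$ are finite symbols whose profiles are $\ii+o(1)$, uniformly for $|z|\le n^{1/2}$. In particular $T\gtrsim n^{1/2}$.

\smallskip\noindent
{\scshape Step 1 (Conditioning).} Let $X_1$ be the Gaussian model of $\hat\zeta+\tau v$, with eigenvalues $x_j$ and field $V_1$. Put $T_1=\tau T/(T+\tau)$ and $\gamma_1=\tau\gamma/(T+\tau)$. The model of $\hat\zeta$ has the same law as $\gamma_1+T_1X_1/\tau+\sqrt{T_1}\,U'$, with $U'$ an independent copy of $U$. Given $X_1$, this is the Gaussian model of
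\[
\zeta_1(v)=\gamma_1+T_1v+\sum_j\frac1{v-x_j/\tau}=\tau\big(v-V_1(\tau v)\big).
\]
Its field differs from that of $\hat\zeta$ by $z/\tau=o(1)$. We apply Lemma~\ref{lem:char} with $K=(\log n)^2$ on a grid of polynomial size. With probability $1-o(1)$,
\begin{equation}\label{flatV}
V_1(z)=\ii+o(1)\qquad\text{uniformly for }|z|\le L,\ \Im z\ge\tau^{1/2}.
\end{equation}
We fix such an $X_1$.

\smallskip\noindent
{\scshape Step 2 (Deletion).} By \eqref{flatV} at $z=\ii L$, we have $\sum_{|x_j|>L}x_j^{-2}\lesssim1/L$, and the number $N'$ of eigenvalues in $[-L,L]$ is $O(L)$. Put
\[
\zeta_2=\zeta_1-\sum_{|x_j|>L}\varphi_{\tau/x_j}=\gamma_2+T_2v+\sum_{|x_j|\le L}\frac1{v-x_j/\tau}.
\]
Then $T_2=\tau+O(1)$ and $\sum_{|x_j|>L}|\tau/x_j|^3\lesssim1/\tau$. Taking real parts at $v=\ii\tau/2$ shows that $\gamma_2=O(\tau)$.

Let $F$ be as in \eqref{testQ}, with $Q^{C_0}=\tau^{1/2}$. By Lemmas~\ref{lem:trunc} and \ref{lem:exchange}, the numbers $\E_\zeta F$, $\E_{\hat\zeta}F$ and the average of $\E_{\zeta_2}F$ over $X_1$ agree up to $o(1)$. By \eqref{polylog} the cutoff in $F$ is negligible for $\hat\zeta$. Taking $f=1$ shows that it is negligible in all three cases. It therefore remains to prove the claim for $\zeta_2$.

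\smallskip\noindent
{\scshape Step 3 (Regular initial data).} Let $h(z)=\sum_{|x_j|\le L}(x_j-z)^{-1}$. For $|z|\le L/2$ we have $\Im h(z)=\Im V_1(z)+O(\Im z/L)$. With \eqref{flatV} this shows that $N'\sim L$. It also shows that $\Im h\sim1$ for $|\Re z|\le L/4$ and $\tau^{1/2}\le\Im z\le cL$. By Harnack's inequality the same holds up to $\Im z=10N'$.

Up to a shift by $O(\tau)$ and a dilation by $1+o(1)$, the model of $\zeta_2$ is $\diag(x_j)_{|x_j|\le L}+\sqrt{\tau'}\,U$ with $\tau'=\tau+O(1)$. After division by $N'$, the theorem of \cite{LSY} applies. By \cite{Bia}, the density of the free convolution at $x$, normalized to total mass $N'$, is $\Im\omega/(\pi\tau')$. Here $\omega=x+\tau'h(\omega)$ lies on the boundary of $\{\omega\in\Hh:\tau'\Im h(\omega)<\Im\omega\}$, and $|\omega-x|\le(\tau'N')^{1/2}=o(L)$. For $x=o(L)$, \eqref{flatV} shows that this density is $1/\pi+o(1)$.

The sine process is determined by its correlation functions, so the spectrum converges to it in distribution. Moreover, the mean number of eigenvalues per unit interval is bounded for $|x|\le cL^{9/10}$. The remaining eigenvalues contribute $O(N'L^{-9/5})=o(1)$ to $\Im V(z)$. Thus the tails of the sum $\Im V(z)$ are uniformly small in mean, and the claim follows.
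\end{proof}

\section{The Dyson equation without a uniform bound}\label{sec:dyson}

From now on we assume {\bf A1--3} and \eqref{cond}.

\subsection{Structural bounds}

Let $|B|$ be the matrix of absolute values of the entries of $B$. Since $\norm\Phi\lesssim1$, {\bf A2} gives
\begin{equation}\label{cov}
\sum_\alpha|\Tr B_\alpha R|^2\le\sum_\alpha\big(\Tr|B_\alpha||R|\big)^2\lesssim N^{-1}\norm R_2^2 .
\end{equation}
Applied to matrices of rank one, this yields $\norm{\cS[R]}\lesssim N^{-1}\norm R_1$. The self-energy of $U/\sqrt N$ is $\cS_0[R]=\avg R+(\kappa-1)R^{\mathrm T}/N$. By {\bf A3}, $\cS-c\cS_0$ is the self-energy of a Gaussian matrix for some $c\sim1$. Hence $\cS[R]\sim\avg R$ for $R\ge0$.

The imaginary part of \eqref{MDE} reads
\[
\Im M=MK_1M^*=M^*K_1M,\qquad K_1:=\Im z+\cS[\Im M]\sim\Im z+\rho(z).
\]
Therefore
\begin{equation}\label{struct}
MM^*\sim M^*M\sim\frac{\Im M}{\Im z+\rho},\qquad\norm M_2^2\lesssim N,\qquad\norm M\lesssim\frac1\rho .
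\end{equation}
We use no other bound on $M$.

\subsection{A matching ensemble}

Let $t=\Lambda^{-\delta}$, where $\delta>0$ is a small absolute constant fixed below. Let $t_1=Ct$ with a large constant $C$.

\begin{lemma}[Moment matching]\label{lem:match}
There are $L_0\sim1$ and independent variables $\xi'_\alpha\in[-L_0,L_0]$ with the following properties. The law of $\xi_\alpha'$ dominates $t$ times the uniform law on $[-L_0,L_0]$. If $g_\alpha$ are independent standard Gaussians, then $\xi_\alpha^t=\xi_\alpha'+\sqrt{t_1}g_\alpha$ has the same first three moments as $\xi_\alpha$, and the fourth moments differ by $O(t)$.
\end{lemma}

\begin{proof}
Let $s>0$, $m\in\R$ and $k\ge s^2+m^2/s$, and put $b=k/s-m^2/s^2\ge s$. Take the centered law on the two roots of $x^2-(m/s)x-b$ with probability $s/b$, and the value $0$ otherwise. This law has moments $0,s,m,k$.

Let $\xi'_\alpha$ be uniform on $[-L_0,L_0]$ with probability $t$. Otherwise let it have the law just described, with
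\[
s=\frac{1-t_1-tL_0^2/3}{1-t},\qquad m=\frac{\E\xi_\alpha^3}{1-t},\qquad k=\max\{\E\xi_\alpha^4,\ s^2+m^2/s\}.
\]
Since $\E\xi_\alpha^4\ge1+(\E\xi_\alpha^3)^2$, we have $k=\E\xi_\alpha^4+O(t)$. For small $t$ the roots are bounded in terms of the constants in {\bf A1}, and we choose $L_0$ larger than this bound.
\end{proof}

Let $H^t=A+\sum_\alpha\xi_\alpha^tB_\alpha$. By {\bf A3} we can write, in distribution,
\begin{equation}\label{split}
H^t=H'+\sqrt{t/N}\,U,\qquad H'=A+\sum_\alpha\xi'_\alpha B_\alpha+\Gamma,
\end{equation}
where $\Gamma$ is a centered Gaussian matrix and all terms are independent. The self-energy of $H'$ is $\cS'=\cS-t\cS_0$. It is completely positive.

The quantile function of $\xi_\alpha'$ is $O(1/t)$-Lipschitz. By \eqref{cov}, $H'$ is therefore a function of a standard Gaussian vector, with Lipschitz constant $O(t^{-1}N^{-1/2})$ for the norm $\norm\cdot_2$. The Gaussian Poincar\'e inequality in $L^p$ \cite{Pis} gives
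\begin{equation}\label{poincare}
\norm{f(H')-\E f(H')}_{L^p}\lesssim t^{-1}N^{-1/2}\big\lVert\,\norm{\nabla f(H')}_2\big\rVert_{L^p},\qquad p\ge2 .
\end{equation}

The map $\cS-t\avg\cdot$ preserves positivity. Let $\widetilde M$ solve \eqref{MDE} with this map in place of $\cS$, and let $\tilde\varrho$ be its density of states. By uniqueness,
\begin{equation}\label{subord}
M(z)=\widetilde M(\omega),\qquad\omega=z+t\avg{M(z)} .
\end{equation}
As $z$ runs over $\Hh$, the point $\omega$ runs over
\[
\mathbb D=\Big\{\omega\in\Hh:\ t\int|x-\omega|^{-2}\tilde\varrho(\dd x)<1\Big\}.
\]
This domain is invariant under upward translations.

\subsection{The resolvent of $H'$}

\begin{proposition}[Resolvent above the scale $N^{-1/2}$]\label{prop:res}
Let $\omega\in\mathbb D$ with $\sigma:=\Im\omega\ge N^{-1/2}\Lambda^{1/4}$. Put $G=(H'-\omega)^{-1}$, $M=\widetilde M(\omega)$ and $J(\omega)=N\sigma^4\int|x-\omega|^{-4}\tilde\varrho(\dd x)$. If $\delta$ is small enough, then for every fixed $p$ and all deterministic $x,y$,
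\begin{align}
\norm{(G-M)_{xy}}_{L^p}&\lesssim\Lambda^{1/8}N^{-1/2}\norm{Mx}\norm{My},\label{iso}\\
\sigma\norm{\Tr(G-M)}_{L^2}&\lesssim\Lambda^{-1/8}(1+J(\omega))^{1/2}.\label{trace}
\end{align}
\end{proposition}

\begin{proof}
All exponents of $t$ in this proof are absolute constants. We choose $\delta$ so that every power $t^{-C}$ that occurs is at most $\Lambda^{1/8}$. Thus $t^{-C}N^{-1/2}=o(\sigma)$. Let $\bG=\E G$, $\oG=G-\bG$ and
\[
u(x)^2=\E\norm{Gx}^2=\Im\bG_{xx}/\sigma .
\]
In Steps 1--3 we assume that
\begin{equation}\label{boot}
\Im\avg\bG\le4\sigma/t .
\end{equation}

\noindent
{\scshape Step 1 (Fluctuations).} The gradient of $G_{xy}$ has norm at most $\norm{Gx}\norm{Gy}$. Apply \eqref{poincare} to $\norm{Gx}^2=\Im G_{xx}/\sigma$. Since $t^{-1}N^{-1/2}=o(\sigma)$, the $L^p$-norm of this variable is at most $2u(x)^2$. A second application gives
\begin{equation}\label{fluct}
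\norm{\oG_{xy}}_{L^p}\lesssim t^{-1}N^{-1/2}u(x)u(y).
\end{equation}

\noindent
{\scshape Step 2 (The equation for $\bG$).} Let $D=1+(\omega-A+\cS'[\bG])\bG$. By Taylor's formula and the lower bound on the law of $\xi'_\alpha$,
\[
|\E\xi_\alpha'f(\xi_\alpha')-\E(\xi_\alpha')^2\,\E f'(\xi_\alpha')|\lesssim\int_{-L_0}^{L_0}|f''|\lesssim t^{-1}\E|f''(\xi_\alpha')| .
\]
We apply this, and Gaussian integration by parts for $\Gamma$, to $1+(\omega-A)\bG=\E(H'-A)G$. For every deterministic $R$ we obtain
\begin{equation}\label{twoterms}
|\Tr RD|\lesssim\E\big|\Tr\cS'[\oG]\oG R\big|+t^{-1}\sum_\alpha\E\big|\Tr B_\alpha GB_\alpha GB_\alpha GR\big| .
\end{equation}
Define vectors $g,h$ by $g_k=u(e_k)$ and $h_k=u(Re_k)$. By \eqref{boot}, $\norm g^2\le4N/t$.

Both $\cS$ and $\cS_0$ have the form $\sum_\alpha B_\alpha\cdot B_\alpha$ with matrices that satisfy {\bf A2}. By \eqref{fluct} and \eqref{cov}, each of them contributes to the first term of \eqref{twoterms} at most a constant times
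\[
t^{-2}N^{-1}\sum_\alpha\avg{h,|B_\alpha|g}\avg{g,|B_\alpha|g}\lesssim t^{-2}N^{-2}\norm h\norm g^3\lesssim t^{-4}N^{-1/2}\norm h .
\]

For the second term, let $P$ and $P'$ be the matrices with entries $\norm{G_{kl}}_{L^3}$ and $\norm{(GR)_{kl}}_{L^3}$. Since $\norm\bG_2\le\norm g$ and $\norm{\bG R}_2\le\norm h$, \eqref{fluct} gives
\[
\norm P_2\lesssim t^{-2}N^{1/2},\qquad\norm{P'}_2\lesssim t^{-2}\norm h .
\]
By {\bf A2} and H\"older's inequality, the summand with $\alpha\mapsto(i,j)$ is at most $N^{-3/2}$ times a sum of eight products. Each product consists of two entries of $\Phi P\Phi$ and one entry of $\Phi P'\Phi$, and each of $i$ and $j$ occurs in it three times as an index. Up to transpositions, it thus has the form $a_{ii}b_{jj}c_{ij}$ or $a_{ij}b_{ij}c_{ij}$. In both cases the sum over $i,j$ is at most $\norm a_2\norm b_2\norm c_2$. We conclude that
\begin{equation}\label{Dbound}
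|\Tr RD|\lesssim t^{-7}N^{-1/2}\Big(\sum_ku(Re_k)^2\Big)^{1/2}.
\end{equation}

In particular $\norm{Dy}\lesssim t^{-7}N^{-1/2}u(y)$. We take the imaginary part of $\avg{\bG y,Dy}$ and use \eqref{boot} and $\norm{\bG y}\le u(y)$. This gives
\[
\sigma u(y)^2\lesssim\sigma t^{-1}\norm{\bG y}^2+t^{-7}N^{-1/2}u(y)^2,\qquad\text{so}\qquad u(y)\lesssim t^{-1/2}\norm{\bG y}.
\]
The matrix $\bG$ is invertible because $\Im\bG>0$. Let $d=-D\bG^{-1}$. Replacing $R$ by $\bG^{-1}R$ in \eqref{Dbound}, we find
\begin{equation}\label{perturbed}
-\bG^{-1}=\omega-A+\cS'[\bG]+d,\qquad\norm d_2\lesssim t^{-8}N^{-1/2}.
\end{equation}

\noindent
{\scshape Step 3 (Stability).} By \eqref{subord}, $M$ solves \eqref{perturbed} with $d$ replaced by $d_M=t(\kappa-1)M^{\mathrm T}/N$. By \eqref{struct}, $\norm{d_M}_2\lesssim N^{-1/2}$. Put $d'=d-d_M$ and $Y=M^{-1}-\bG^{-1}$. Then
\[
\bG-M=MY\bG=\bG YM,\qquad Y=\mathcal K[Y]+d',\qquad\mathcal K[R]:=\cS'[MR\bG].
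\]
Let $K_1=-\Im M^{-1}$ and $K_2=-\Im\bG^{-1}$. By \eqref{boot}, \eqref{perturbed} and the definition of $\mathbb D$, we have $\sigma\lesssim K_1,K_2\lesssim\sigma/t$. The imaginary parts of the two equations also give
\[
\cS'[\Im M]\le K_1-\sigma\le(1-ct)K_1,\qquad\cS'[\Im\bG]\le K_2 .
\]
Suppose that $\norm{K_1^{-1/2}RK_2^{-1/2}}\le1$. Then the first of the following block matrices is positive semidefinite:
\[
\begin{pmatrix}K_1&R\\R^*&K_2\end{pmatrix},\qquad
\begin{pmatrix}\Im M&MR\bG\\(MR\bG)^*&\Im\bG\end{pmatrix},\qquad
\begin{pmatrix}(1-ct)K_1&\mathcal K[R]\\\mathcal K[R]^*&K_2\end{pmatrix}.
\]
So is the second, by congruence with $\diag(M,\bG^*)$. So is the third, by complete positivity of $\cS'$. Thus $\mathcal K$ contracts this weighted norm by the factor $(1-ct)^{1/2}$. In the operator norm it follows that
\begin{equation}\label{stab}
\norm{(1-\mathcal K)^{-1}[R]}\lesssim t^{-2}\norm R .
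\end{equation}

Hence $\norm Y\lesssim t^{-10}N^{-1/2}$ and $\norm{\bG Y}=o(1)$. Since $\bG=(1+\bG Y)M$, we get $\norm{\bG y}\lesssim\norm{My}$. By \eqref{struct},
\[
|(\bG-M)_{xy}|\lesssim t^{-10}N^{-1/2}\norm{Mx}\norm{My}.
\]
With \eqref{fluct} this proves \eqref{iso}. It also gives $|\avg{\bG-M}|=o(\sigma)$, so that $\Im\avg\bG\le2\sigma/t$. Condition \eqref{boot} holds for large $\sigma$. By continuity along the vertical ray above $\omega$, it therefore always holds.

\smallskip\noindent
{\scshape Step 4 (The trace).} Here we use that $d'$ is small in the Hilbert--Schmidt norm. H\"older's inequality gives $\norm{Md'\bG}_1\lesssim\norm M_4^2\norm{d'}_2$, and hence $\norm{\mathcal K[d']}\lesssim N^{-1}\norm M_4^2\norm{d'}_2$. Since $Y=d'+(1-\mathcal K)^{-1}\mathcal K[d']$, the bounds \eqref{stab} and \eqref{struct} yield
\[
|\Tr(\bG-M)|=|\Tr MY\bG|\lesssim t^{-2}\norm M_4^2\norm{d'}_2 .
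\]
We apply the operator Schwarz inequality twice to the Stieltjes representation of $\widetilde M$. This shows that $\sigma^4\norm M_4^4\le J(\omega)$. Thus
\begin{equation}\label{bias}
\sigma|\Tr(\bG-M)|\lesssim t^{-10}\Lambda^{-1/4}J(\omega)^{1/2}.
\end{equation}
For real $x$ we have
\[
\frac{\sigma^4}{|x-\omega|^4}\sim\sigma\Im\frac1{x-\omega}-\frac\sigma2\Im\frac1{x-\omega-\ii\sigma}.
\]
So \eqref{bias} at $\omega$ and at $\omega+\ii\sigma$ gives $\sigma^4\E\norm G_4^4\lesssim1+J(\omega)$. By \eqref{poincare},
\[
\sigma\norm{\Tr\oG}_{L^2}\lesssim\sigma t^{-1}N^{-1/2}(\E\norm G_4^4)^{1/2}\lesssim t^{-1}\Lambda^{-1/4}(1+J(\omega))^{1/2}.
\]
This proves \eqref{trace}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:shape} and \ref{thm:univ}}\label{sec:proofs}

Throughout this section we assume that $v_N\to v$, passing to a subsequence if necessary.

\subsection{The matrix with a Gaussian component}

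Put $T=t\Lambda\to\infty$ and $\omega(w)=E+t\Re\avg{M_*}+t\rho_*w$. By \eqref{split} and the invariance of $U$, the matrix $(H^t-E)/\eta_*$, given $H'$, is the Gaussian model of the finite symbol
\[
\zeta(w)=\frac{\omega(w)-E-t\avg{(H'-\omega(w))^{-1}}}{\eta_*}.
\]
Its coefficient of $w$ is $T$, and its poles are the preimages under $\omega(\cdot)$ of the eigenvalues of $H'$. Let $\zeta_N$ be the same function with $(H'-\omega)^{-1}$ replaced by $\widetilde M(\omega)$. It is deterministic and of the form \eqref{finite}. By \eqref{subord}, its profile is $\hat v_N(z)=v_N(z)+z/T$, and $\omega(\hat v_N(z))\in\mathbb D$. Note that $\hat v_N\to v$.

\begin{lemma}[Profile of the conditional model]\label{lem:profile}
We have $v_\zeta\to v$ in probability.
\end{lemma}

\begin{proof}
Let $n=1+1/|\hat v_N'(\ii)|$. The real part of \eqref{deriv} at $\hat v_N(\ii)$ shows that $J(\omega(w))\lesssim n$ for $w$ in compact subsets of $\Hh$. For such $w$ we have $\Im\omega(w)\sim t\rho_*=N^{-1/2}\Lambda^{1/2-\delta}$. So \eqref{trace} gives
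\begin{equation}\label{symbolerr}
\norm{\zeta(\hat v_N(z))-z}_{L^2}=o(\sqrt n)
\end{equation}
for every sequence $z=z_N$ such that $\hat v_N(z)$ stays in a compact set. By passing to subsequences we may assume that $n$ is bounded or diverges, and we may treat \eqref{symbolerr} as an almost sure statement.

If $n$ is bounded, then $v_\zeta(z+o(1))=\hat v_N(z)$ for each fixed $z$. The Schwarz--Pick lemma gives $v_\zeta\to v$.

If $n\to\infty$, then Lemma~\ref{lem:flat} gives $v\equiv\ii$ and $\hat v_N(\sqrt n\,z)\to\ii$. By \eqref{symbolerr} and the Schwarz--Pick lemma, $v_\zeta(\sqrt n\,z)\to\ii$ for each fixed $z$. This function is the profile of $\zeta/\sqrt n$, and its derivative at $\ii$ tends to zero. Lemma~\ref{lem:flat} for $\zeta/\sqrt n$, at the points $z/\sqrt n$, now gives $v_\zeta(z)\to\ii$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
By Lemma~\ref{lem:profile}, $v$ is a limit of profiles of finite symbols, and $v(\ii)=\ii$. Lemma~\ref{lem:symbols}(iii) shows that $v\in\mathcal P$. The converse is proven in Section~\ref{sec:occur}.
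\end{proof}

\subsection{A weighted norm of the resolvent}

Let $\sm_i=\norm{M_*e_i}$ and $\Theta=\diag(\sm_i^{1/2})$. Since $\eta_*=\rho_*/\Lambda$, \eqref{struct} gives
\begin{equation}\label{weights}
\sum_i\sm_i^2\lesssim N,\qquad\rho_*\sm_i\lesssim1,\qquad\norm{M_*^*e_i}\sim\sm_i,\qquad\Im(M_*)_{ii}\lesssim\rho_*\sm_i^2 .
\end{equation}
For a self-adjoint matrix $H$ and $z\in\Hh$ we put
\[
G(z)=(H-E-\eta_*z)^{-1},\qquad Z(z)=\Theta^{-1}G(z)\Theta^{-1},\qquad Z_0=\Theta^{-1}M_*\Theta^{-1}.
\]
Fix a small $\eps>0$ and an even integer $p\ge\max\{6,3/\eps\}$. Let $Q=\Lambda^{5\eps}$.

\begin{lemma}[Resolvent of $H^t$]\label{lem:Z}
For the matrix $H^t$ and each fixed $z\in\Hh$, we have $|Z(z)-Z_0|_p\le Q/2$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Let $R(\cdot)$ be the resolvent of a self-adjoint matrix. Suppose that $|w-w'|\le\theta\min\{\Im w,\Im w'\}$ with $\theta\ge1$. The resolvent identity gives
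\begin{equation}\label{shift}
|(R(w')-R(w))_{xy}|\le2\theta^2\big(\Im R(w)_{xx}\Im R(w)_{yy}\big)^{1/2}.
\end{equation}

By Lemma~\ref{lem:profile} we may restrict to the event $|v_\zeta(\ii)-\ii|\le1/2$. On it, $\Im v_\zeta(\ii\Lambda^\eps)\ge1/2$ by monotonicity, and $|v_\zeta(\ii\Lambda^\eps)|\le2\Lambda^\eps$ by \eqref{harnack}. Given $H'$, we apply Lemma~\ref{lem:char} at $\ii\Lambda^\eps$ with $K=\Lambda^{\eps/3}$. Here $\ell\lesssim\log\Lambda$, so the resulting event $\Omega$ has probability $1-o(1)$. The lemma compares $G(\ii\Lambda^\eps)$ with the resolvent of $H'$ at $\omega(v_\zeta(\ii\Lambda^\eps))$.

We use \eqref{shift} with $\theta\sim\Lambda^\eps$ twice. It moves the first resolvent to $G(z)$, and the second to $G'=(H'-\omega(\hat v_N(\ii)))^{-1}$. This gives
\[
\norm{\mathbf 1_\Omega(G(z)-G')_{ij}}_{L^p}\lesssim\Lambda^{4\eps}\big\lVert(\Im G'_{ii}\Im G'_{jj})^{1/2}\big\rVert_{L^p}.
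\]
By \eqref{iso}, $\norm{(G'-M_*)_{ij}}_{L^p}\lesssim\rho_*\sm_i\sm_j$. With \eqref{weights} we obtain
\[
\norm{\mathbf 1_\Omega(G(z)-M_*)_{ij}}_{L^p}\lesssim\Lambda^{4\eps}\rho_*\sm_i\sm_j .
\]
Since $\sum_i(\rho_*\sm_i)^{p/2}\lesssim\sum_i(\rho_*\sm_i)^2\lesssim\Lambda$, it follows that
\[
\E\,\mathbf 1_\Omega|Z(z)-Z_0|_p^p\lesssim\Lambda^{4\eps p+2}\le Q^p/\Lambda .
\]
Markov's inequality finishes the proof.
\end{proof}

Fix $z_1,\dots,z_k\in\Hh$ with $z_1=\ii$, and a smooth function $f$ that is bounded together with its derivatives. Define
\[
\mathcal O(H)=f\big(\eta_*\Im\Tr G(z_1),\dots,\eta_*\Im\Tr G(z_k)\big)\prod_{l=1}^k\chi\big(Q^{-p}|Z(z_l)-Z_0|_p^p\big).
\]

\begin{lemma}[Comparison]\label{lem:compare}
We have $|\E\,\mathcal O(H)-\E\,\mathcal O(H^t)|\lesssim Q^5(t+\Lambda^{-\delta_0/2})$.
\end{lemma}

\begin{proof}
Let $\widehat B_\alpha=\Theta B_\alpha\Theta$ and $y_\alpha=|\widehat B_\alpha|_1$. By {\bf A2}, $y_\alpha\le2N^{-1/2}(\Phi\sm^{1/2})_i(\Phi\sm^{1/2})_j$. The matrix $\Phi$ is bounded on $\ell^4$ and on $\ell^\infty$. So \eqref{weights} gives
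\begin{equation}\label{ys}
\sum_\alpha y_\alpha^4\lesssim1,\qquad\max_\alpha y_\alpha\lesssim N^{-1/2}\rho_*^{-1}=\Lambda^{-1/2}.
\end{equation}
Let $\partial_\alpha$ be the derivative in the direction $B_\alpha$. We claim that at \emph{every} self-adjoint matrix
\begin{equation}\label{global}
|\partial_\alpha^r\mathcal O|\lesssim(Qy_\alpha)^r,\qquad1\le r\le5 .
\end{equation}

It suffices to consider the support of the cutoff. By \eqref{weights} we have $|(M_*)_{ij}|\lesssim\min\{\sm_i,\sm_j\}$. Therefore
\[
\sum_j|(Z_0)_{ij}|^4\lesssim\sum_j\frac{|(M_*)_{ij}|^2}{\sm_i^2}\lesssim1,
\]
and the same holds for the columns. On the support of the cutoff, every row and column of $Z=Z(z_l)$ thus has $\ell^p$-norm $O(Q)$. In particular all entries of $Z$ are $O(Q)$.

We have $\partial_\alpha^rZ=(-1)^rr!\,Z(\widehat B_\alpha Z)^r$. Expanding in the entries of $\widehat B_\alpha$ writes this as a combination of products of a column and a row of $Z$. Hence $|\partial_\alpha^rZ|_p\lesssim Q(Qy_\alpha)^r$. By H\"older's inequality, the $r$-th derivative of $Q^{-p}|Z-Z_0|_p^p$ is $O((Qy_\alpha)^r)$.

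Next, $\partial_\alpha^r\Tr G=(-1)^rr!\Tr G^2B_\alpha(GB_\alpha)^{r-1}$, and
\[
\eta_*|(G^2)_{ij}|\lesssim(\Im G_{ii}\Im G_{jj})^{1/2}\lesssim Q(\sm_i\sm_j)^{1/2}.
\]
So $\eta_*|\partial_\alpha^r\Tr G|\lesssim(Qy_\alpha)^r$ as well. The chain rule proves \eqref{global}.

Now replace the $\xi_\alpha$ by the $\xi_\alpha^t$ one at a time, and expand to fourth order in the variable being replaced. The terms of order at most three cancel by Lemma~\ref{lem:match}. The fourth order terms differ by $O(t(Qy_\alpha)^4)$. By \eqref{global} for $r=4$ and $r=5$, the remainder is $O(|Qy_\alpha\xi|^{4+\delta_0})$, where $\xi$ is the variable in question. Summing with \eqref{ys} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
For $H^t$, the function $\eta_*\Im\Tr G(z)$ differs by $\Im z/T=o(1)$ from the imaginary part of the field of $\zeta$. By Lemma~\ref{lem:profile}, Proposition~\ref{prop:gauss} and bounded convergence, its finite-dimensional distributions converge to the limit that defines $\Pi_v^\beta$.

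Choose $\eps$ so small that the bound in Lemma~\ref{lem:compare} tends to zero. By Lemma~\ref{lem:Z}, the product of cutoffs in $\mathcal O(H^t)$ tends to one in probability. Lemma~\ref{lem:compare} with $f=1$ shows that the same is true for $H$. For general $f$ it then shows that $\eta_*\Im\Tr G(z)$ has the same limit for $H$ as for $H^t$. As explained after Proposition~\ref{prop:gauss}, this implies $\Xi_N\to\Pi_v^\beta$.

Finally, the cutoff is non-zero for $H$ with probability $1-o(1)$. On this event an eigenvector as in the theorem satisfies
\[
|u_i|^2\le(1+K^2)\,\eta_*\Im G(\ii)_{ii}\lesssim\eta_*Q\,\sm_i\lesssim Q/\Lambda .
\]
Since $\eps$ may be taken arbitrarily small, the proof is complete.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Edges, cusps and poles}

Proposition~\ref{prop:gauss} attaches a point process to every symbol. Replacing $\zeta(v)$ by $s\zeta(sv+b)+x$, with $s>0$ and real $b,x$, dilates this process by $s$ and shifts it by $x$. So the normalization $\zeta(\ii)=\ii$ is no restriction.

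For $\eps=-N^{-1/3}$ the symbols $N\varphi_\eps$ converge to $v^2$. Their Gaussian model is the GOE or GUE at its upper edge, so $v^2$ gives the Airy process.

For $\eps=N^{-1/4}$ the symbols $\alpha v+\frac N2(\varphi_\eps+\varphi_{-\eps})$ converge to $\alpha v-v^3$. This is the model of Br\'ezin and Hikami. It gives the Pearcey process \cite{BH,TW} for $\beta=2$, and its real analogue \cite{CEKS} for $\beta=1$. The boundary values of $\Im v_\zeta$ for $\alpha>0$ and $\alpha<0$ are rescalings of the shapes $\Psi_{\rm edge}$ and $1+\Psi_{\rm min}$ of \cite{QVE}.

Adding finitely many poles to a finite symbol adds as many rows to its Gaussian model. Thus $v^2+\sum_j(v-a_j)^{-1}$ describes critical finite rank perturbations of an edge \cite{BBP,Pec,BV}. Similarly, $\alpha v-v^3+\sum_j(v-a_j)^{-1}$ describes a cusp with inliers \cite{ADMV}. By Theorem~\ref{thm:univ} these processes are universal, and so are those with infinitely many poles.

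\subsection{Every profile occurs}\label{sec:occur}

The constant profile occurs in the bulk of a Wigner matrix. Let $\zeta$ be a symbol with $\zeta(\ii)=\ii$, and choose finite symbols $\zeta_k\to\zeta$. Adding $\lfloor r^3\rfloor(\varphi_{1/r}+\varphi_{-1/r})$ changes a symbol by $O(1/r)$ on compact sets and increases $T$ by about $2r$. So we may assume that the parameters $\gamma,T,a_1,\dots,a_N$ of $\zeta_k$ satisfy $T\to\infty$ and $N\to\infty$.

Put $\eta=(NT)^{-1/2}$, $A=\eta(\gamma+T\diag(a_j))$ and $E=0$. Let $W$ be a Wigner matrix with all variances equal to $1/N$. Then $M$ is diagonal, and \eqref{MDE} gives
\[
N\eta\avg{M(\eta z)}=v_{\zeta_k}(z)-\frac{z-\gamma}T,\qquad M_{jj}(\eta z)=\frac{N\eta}{a_j-v_{\zeta_k}(z)}.
\]
The function $s\mapsto s\Im v_\zeta(\ii s)$ is strictly increasing and equals $1$ at $s=1$. Hence $\eta_*/\eta\to1$, $\Lambda\sim T\to\infty$ and $v_N\to v_\zeta$. This completes the proof of Theorem~\ref{thm:shape}. In this example each pole of $\zeta$ comes from a component of $M$ of size $1/\rho_*$, the largest size allowed by \eqref{struct}.

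\subsection{Optimality of the condition on the spacing}\label{sec:optimal}

Let $W$ be a Wigner matrix, $A=2e_1e_1^*$ and $E=5/2$. The density of states has a component of mass $1/N$ and width of order $N^{-1/2}$ at $E$, and $\eta_*\sim N^{-1/2}$. In the limit, $\Xi_N$ consists of a single point, the outlier. Capitaine, Donati-Martin and F\'eral \cite{CDF} showed that its limiting law on this scale is, after a rescaling, the convolution of the entry distribution with a Gaussian. Two matrices with the same $A$ and $\cS$ can therefore have different local statistics when $\Lambda$ stays bounded.

\begin{thebibliography}{99}\small

\bibitem{ADMV} M.~Adler, J.~Del\'epine, P.~van Moerbeke and P.~Vanhaecke, \emph{A PDE for non-intersecting Brownian motions and applications}, Adv. Math. \textbf{226} (2011), 1715--1755.

\bibitem{QVE} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger, \emph{Quadratic vector equations on complex upper half-plane}, Mem. Amer. Math. Soc. \textbf{261} (2019), no.~1261; arXiv:1506.05095.

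\bibitem{AEK2} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger, \emph{Universality for general Wigner-type matrices}, Probab. Theory Related Fields \textbf{169} (2017), 667--727.

\bibitem{AEK3} O.~Ajanki, L.~Erd\H os and T.~Kr\"uger, \emph{Stability of the matrix Dyson equation and random matrices with correlations}, Probab. Theory Related Fields \textbf{173} (2019), 293--373.

\bibitem{AltEK} J.~Alt, L.~Erd\H os and T.~Kr\"uger, \emph{The Dyson equation with linear self-energy: spectral bands, edges and cusps}, Doc. Math. \textbf{25} (2020), 1421--1539.

\bibitem{AEKS} J.~Alt, L.~Erd\H os, T.~Kr\"uger and D.~Schr\"oder, \emph{Correlated random matrices: band rigidity and edge universality}, Ann. Probab. \textbf{48} (2020), 963--1001.

\bibitem{AL} T.~Assiotis and F.~Li, \emph{Infinite-dimensional Dyson Brownian motion(s)}, arXiv:2609.26386.

\bibitem{BBP} J.~Baik, G.~Ben Arous and S.~P\'ech\'e, \emph{Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices}, Ann. Probab. \textbf{33} (2005), 1643--1697.

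\bibitem{Bia} P.~Biane, \emph{On the free convolution with a semi-circular distribution}, Indiana Univ. Math. J. \textbf{46} (1997), 705--718.

\bibitem{BV} A.~Bloemendal and B.~Vir\'ag, \emph{Limits of spiked random matrices II}, Ann. Probab. \textbf{44} (2016), 2726--2769.

\bibitem{BoH} P.~Bourgade and J.~Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.

\bibitem{BH} E.~Br\'ezin and S.~Hikami, \emph{Universal singularity at the closure of a gap in a random matrix theory}, Phys. Rev. E \textbf{57} (1998), 4140--4149.

\bibitem{CDF} M.~Capitaine, C.~Donati-Martin and D.~F\'eral, \emph{The largest eigenvalues of finite rank deformation of large Wigner matrices: convergence and nonuniversality of the fluctuations}, Ann. Probab. \textbf{37} (2009), 1--47.

\bibitem{CP} M.~Capitaine and S.~P\'ech\'e, \emph{Fluctuations at the edges of the spectrum of the full rank deformed GUE}, Probab. Theory Related Fields \textbf{165} (2016), 117--161.

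\bibitem{CEKS} G.~Cipolloni, L.~Erd\H os, T.~Kr\"uger and D.~Schr\"oder, \emph{Cusp universality for random matrices II: the real symmetric case}, Pure Appl. Anal. \textbf{1} (2019), 615--707.

\bibitem{EHR} L.~Erd\H os, J.~Henheik and V.~Riabov, \emph{Cusp universality for correlated random matrices}, arXiv:2410.06813.

\bibitem{EKS1} L.~Erd\H os, T.~Kr\"uger and D.~Schr\"oder, \emph{Random matrices with slow correlation decay}, Forum Math. Sigma \textbf{7} (2019), e8.

\bibitem{EKS2} L.~Erd\H os, T.~Kr\"uger and D.~Schr\"oder, \emph{Cusp universality for random matrices I: local law and the complex Hermitian case}, Comm. Math. Phys. \textbf{378} (2020), 1203--1278.

\bibitem{EYY} L.~Erd\H os, H.-T.~Yau and J.~Yin, \emph{Bulk universality for generalized Wigner matrices}, Probab. Theory Related Fields \textbf{154} (2012), 341--407.

\bibitem{HRS} J.~W.~Helton, R.~Rashidi Far and R.~Speicher, \emph{Operator-valued semicircular elements: solving a quadratic matrix equation with positivity constraints}, Int. Math.Res. Not. (2007), no.~22, rnm086.

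\bibitem{HL} J.~Huang and B.~Landon, \emph{Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials}, Probab. Theory Related Fields \textbf{175} (2019), 209--253.

\bibitem{LSY} B.~Landon, P.~Sosoe and H.-T.~Yau, \emph{Fixed energy universality of Dyson Brownian motion}, Adv. Math. \textbf{346} (2019), 1137--1332.

\bibitem{LS} J.~O.~Lee and K.~Schnelli, \emph{Extremal eigenvalues and eigenvectors of deformed Wigner matrices}, Probab. Theory Related Fields \textbf{164} (2016), 165--241.

\bibitem{NV} T.~Neuschel and M.~Venker, \emph{Boundary asymptotics of non-intersecting Brownian motions: Pearcey, Airy and a transition}, Nonlinearity \textbf{37} (2024), 035008.

\bibitem{PS} L.~Pastur and M.~Shcherbina, \emph{Eigenvalue Distribution of Large Random Matrices}, Amer. Math. Soc., 2011.

\bibitem{Pec} S.~P\'ech\'e, \emph{The largest eigenvalue of small rank perturbations of Hermitian random matrices}, Probab. Theory Related Fields \textbf{134} (2006), 127--173.

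\bibitem{Pis} G.~Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. \textbf{1206}, Springer, 1986, 167--241.

\bibitem{SW} P.~von Soosten and S.~Warzel, \emph{Non-ergodic delocalization in the Rosenzweig--Porter model}, Lett. Math. Phys. \textbf{109} (2019), 905--922.

\bibitem{TV} T.~Tao and V.~Vu, \emph{Random matrices: universality of local eigenvalue statistics}, Acta Math. \textbf{206} (2011), 127--204.

\bibitem{TW} C.~Tracy and H.~Widom, \emph{The Pearcey process}, Comm. Math. Phys. \textbf{263} (2006), 381--400.

\end{thebibliography}
\end{document}
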